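\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}\newcommand{\fn}{\mathfrak n}
\newcommand{\fc}{\mathfrak c}\newcommand{\fs}{\mathfrak s}
\newcommand{\hG}{\widehat G}\newcommand{\hX}{\widehat X}
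\newcommand{\tM}{\widetilde M}
\numberwithin{equation}{section}

\title{Superrigidity of real-analytic actions of lattices in $\SL(n,\R)$\\
up to quadratic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a lattice $\Gamma<\SL(n,\R)$ act real-analytically on a closed
connected manifold of dimension $m\le(n-5)^2/6$. We prove that the action
is the product of an analytic action of $\SL(n,\R)$ and a commuting action
through a compact group, unless its suspension carries a Levi-invariant
measure with nilmanifold fibers. In that case a finite-index subgroup of
$\Gamma$ embeds in $\GL(m,\Z)$. No invariant measure and no hyperbolicity
are assumed. For the cocompact lattices defined by division algebras of
degree $n$ over $\Q$, every action in this range therefore extends to
$\SL(n,\R)$ after finite-index restriction.
\end{abstract}

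\tableofcontents

\section{Introduction}

By Margulis's superrigidity theorem, a linear representation of a lattice
in $\SL(n,\R)$, $n\ge3$, is the product of a representation of the ambient
group and a commuting bounded representation \cite{Margulis}. The Zimmer
program asks what remains of this when the target is the diffeomorphism
group of a closed manifold \cite{ZimmerICM,Fisher}. The statement cannot
remain unchanged, because $\SL(n,\Z)$ acts on the $n$-torus and a connected
group acts trivially on homology. We prove that, for real-analytic actions
in all dimensions up to a constant multiple of $n^2$, tori are the only
obstruction.

Throughout, $G=\SL(n,\R)$, $\Gamma<G$ is any lattice, and
$\alpha:\Gamma\to\Diff^\omega(M)$ is an action on a closed connected
real-analytic manifold of dimension $m\ge1$, where
\begin{equation}\label{eq:range}
 n\ge13,\qquad m\le\frac{(n-5)^2}{6}.
\end{equation}
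We say that $\alpha$ \emph{extends} if there are an analytic action $\beta$
of $G$ on $M$, a compact Lie group $K_0$ of analytic diffeomorphisms
commuting with $\beta(G)$, and a homomorphism $\chi:\Gamma\to K_0$ such that
\[
 \alpha(\gamma)=\beta(\gamma)\,\chi(\gamma)\qquad(\gamma\in\Gamma).
\]

\subsection{Extension and toral measures}

The suspension of $\alpha$ is the bundle $X=(G\times M)/\Gamma$ over
$G/\Gamma$, where $(g,x)\gamma=(g\gamma,\alpha(\gamma)^{-1}x)$. The group
$G$ acts on it from the left. A probability on $X$ is
\emph{Haar-projecting} if its image on $G/\Gamma$ is the invariant
probability. Put
\[
 k=\Bigl\lceil\sqrt{(n-3)^2-4m}\,\Bigr\rceil,
\]
and let $L\cong\SL(k,\R)$ be the upper left block of $G$. The suspension
always carries Haar-projecting $L$-invariant probabilities
(Lemma~\ref{lem:measure}).

\begin{definition}\label{def:toral}
An ergodic Haar-projecting $L$-invariant probability $\mu$ on $X$ is
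\emph{toral} if some ergodic compact group extension $(Y,\eta)$ of $(X,\mu)$
carries a locally free, measure-preserving action of a simply connected
nilpotent Lie group $N$ with the following properties. The orbits of $N$
are compact nilmanifolds contained in the fibers of $Y\to G/\Gamma$, and
$L$ normalizes the action through a nontrivial continuous homomorphism
$L\to\operatorname{Aut}(N)$.
\end{definition}

The basic example is Haar measure on the suspension of the action of
$\SL(n,\Z)$ on the torus, with $N=\R^n$.

\begin{theorem}[Superrigidity of analytic actions]\label{thm:main}
Under \eqref{eq:range}, exactly one of the following holds.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \textbf{Extension to the ambient group.} The action $\alpha$ extends.
\item \textbf{Toral alternative.} The suspension carries a toral measure.
\end{enumerate}
In case \textup{(2)}, a finite-index subgroup of $\Gamma$ embeds in
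$\GL(m,\Z)$.
\end{theorem}

Alternative (1) requires neither a finite-index subgroup nor a covering of
$M$. The arithmetic conclusion is sharp. A finite-index subgroup that embeds
in $\GL(m,\Z)$ acts on the $m$-torus, and that action does not extend.

\subsection{Lattices without small integral representations}

By the arithmeticity theorem, $\Gamma$ is commensurable with the integer
points of a form of $\SL_n$ over a totally real number field $F$.

\begin{corollary}[Unconditional extension]\label{cor:arith}
Assume \eqref{eq:range}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $n[F:\Q]>m$, then $\alpha$ extends. This holds throughout the range
\eqref{eq:range} when $[F:\Q]\ge n/6$.
\item If $\Gamma$ is commensurable with the norm-one units of an order in a
central division algebra of degree $n$ over $\Q$, then $\alpha$ agrees on a
finite-index subgroup with an analytic action of $G$.
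\end{enumerate}
\end{corollary}

\begin{corollary}[Topological obstructions]\label{cor:top}
Assume \eqref{eq:range}, and suppose that no finite-index subgroup of
$\Gamma$ embeds in $\GL(m,\Z)$. If $\alpha(\Gamma)$ is infinite, then $M$ is
not aspherical, and $M$ admits a metric of positive scalar curvature.
\end{corollary}

We do not classify the actions in alternative (2), and we do not treat
$C^\infty$ actions. The constant $1/6$ comes from the method, and we do not
claim that it is optimal.

\subsection{Relation to earlier work}

\paragraph{Actions without an invariant volume.}
Brown, Fisher and Hurtado proved that actions in dimension below $n-1$ have
finite image \cite{BFH}. Brown, Rodriguez Hertz and Wang showed that the
infinite actions in dimension $n-1$ are projective \cite{BRHWb}. For
dimension $n$, Fisher and Melnick conjectured that an infinite action either
extends or is built by surgery with the tori of the Katok--Lewis examples
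\cite{FMel,KL}. Brown and Lee obtained the measurable torus from positive
entropy \cite{BL}, and Rodriguez Hertz and Wang proved the conjecture for
analytic actions \cite{RHW}. We know of no earlier extension theorem for
general actions in dimension greater than $n$. Theorem~\ref{thm:main}
carries the dichotomy of \cite{RHW} from dimension $n$ to quadratic
dimension, without the description of the surgery. The actions of $G$ in
alternative (1) form a large class, since one can induce any flow from a
parabolic subgroup. Son classified the analytic ones for $n\le m\le2n-3$
\cite{Son}.

\paragraph{Invariant measures.}
In \cite{RHWvol}, Rodriguez Hertz and Wang show that an analytic lattice
action preserving an ergodic volume is homogeneous on an open dense set, in
every dimension. They also announce a classification of all
lattice-invariant probabilities. The actions considered here need not have
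such a probability. We use their idea that constant changes of linearizing
coordinates generate a Lie group. To show that this group accounts for the
whole fiber measure, we adapt the unipotent drift in Ratner's theorem
\cite{Ratner}, in the form given by Einsiedler for semisimple groups
\cite{Einsiedler}.

\paragraph{Centralizers.}
Letting a centralizer act on a finite-dimensional space of equivariant
measurable maps goes back to Margulis's proof of superrigidity. Farb and
Shalen used fixed sets of commuting subgroups to study analytic actions
\cite{FS}. Our treatment of compact cocycles, by property $(T)$ and
commuting subgroups, is in the spirit of Popa and Vaes \cite{PV}. From
\cite{RHW} we use analytic germ cocycle superrigidity, stated as
Theorem~\ref{thm:germ}. We do not use its collar constructions or its global
assembly.

\subsection{Organization of the proof}

Suppose for a moment that $\alpha$ is the restriction of an action $\beta$
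of $G$. Each $x\in M$ then defines a $\Gamma$-equivariant map
$g\mapsto\beta(g)^{-1}x$ from $G$ to $M$. In the range \eqref{eq:range}, this
map is invariant under a large block subgroup. We reverse this observation.
Let $\tM$ be the set of measurable equivariant maps that are invariant under
some $3\times3$ block. The group $G$ acts on $\tM$ by translation, and the
problem is to identify $\tM$ with $M$.

Section~\ref{sec:tools} collects the preliminary results.
Section~\ref{sec:homog} proves that ergodic $L$-invariant measures have
homogeneous fibers. Section~\ref{sec:toral} treats the case in which $L$
expands these fibers. In the remaining case, Section~\ref{sec:isometric}
shows that all such measures are graphs. This makes $\tM$ compact.
Section~\ref{sec:manifold} gives $\tM$ an analytic structure, and
Section~\ref{sec:proofs} proves that evaluation at the identity is a
diffeomorphism $\tM\to M$.

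\section{Suspension measures and analytic germs}\label{sec:tools}

\subsection{Block subgroups}

For a subspace $E\subset\R^n$, let $L_E\cong\SL(E)$ consist of the elements
of $G$ that preserve $E$ and fix $E^\perp$ pointwise. Thus $L=L_{\R^k}$.
The definition of $k$ and \eqref{eq:range} give
\begin{equation}\label{eq:k}
 2m<k(k-1),\qquad 2k\ge n+3,\qquad 8\le k\le n-3.
\end{equation}
Indeed, $k^2-2m\ge(n-3)^2-(n-5)^2=4n-16>k$. Also
$12k^2-3(n+2)^2\ge n^2-4n-104>0$.

\begin{lemma}[Small representations]\label{lem:rep}
An $L$-module $V$ of dimension at most $m$ is a sum of trivial, standard and
dual modules. Each vector of $V$ is fixed by some $L_E<L$ with $\dim E\ge3$.
Each pair of vectors is fixed by some $L_E<L$ with $\dim E\ge2$.
\end{lemma}
\begin{proof}
Every other irreducible module has dimension at least $k(k-1)/2>m$. The
number $r$ of nontrivial summands therefore satisfies $2r\le k-2$. The
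nontrivial components of a vector of $V$ are $r$ vectors or covectors of
$\R^k$. Take $E\subset\R^k$ orthogonal to the vectors and annihilated by the
covectors.
\end{proof}

\begin{lemma}[Subalgebras of small codimension]\label{lem:subalg}
Let $n'\in\{n-3,n\}$. A subalgebra $\fs\subset\mathfrak{sl}(n',\R)$ of
codimension at most $m$ contains the Lie algebra of $L_E$ for some
$E\subset\R^{n'}$ of dimension $k$.
\end{lemma}
\begin{proof}
The connected upper triangular group is split solvable. It therefore fixes
a point $\fs_0$ in the closure of the conjugacy class of $\fs$ in the
Grassmannian. Let $\mathfrak b$ be its Lie algebra. Then
$\mathfrak q=\fs_0+\mathfrak b$ is a parabolic subalgebra, and $\fs_0$ is an
ideal of $\mathfrak q$ containing all negative root spaces of $\mathfrak q$.
Hence $\fs_0$ contains the special linear algebra of each diagonal block.

Let $n_i$ be the block sizes and $b$ the largest of them. We have
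$n'^2-\sum n_i^2\le2m$. If $b<n'/2$, the left side exceeds $n'^2/2$, which
is impossible. So $b\ge n'/2$, and $b(n'-b)\le m$. This gives
$(2b-n')^2\ge n'^2-4m$, and thus $2b-n'\ge k$.

Let $\fl_0\subset\fs_0$ be the algebra of this block. Every subalgebra near
$\fs_0$ contains a conjugate of $\fl_0$. This is Richardson's stability
argument \cite{Richardson}, which we recall. Choose an $\fl_0$-invariant
complement $\mathfrak w$ to $\fs_0$. A nearby subalgebra is the graph of a
small linear map $\varphi:\fs_0\to\mathfrak w$. Put
$\varphi_0=\varphi|_{\fl_0}$, a $1$-cochain of $\fl_0$. Conjugation by
$\exp\mathfrak w$ changes $\varphi_0$, to first order, by an arbitrary
coboundary. By the implicit function theorem we may assume that $\varphi_0$
lies in a fixed complement of the coboundaries. The subalgebra condition
gives $\|d\varphi_0\|=O(\|\varphi_0\|^2)$. Since $H^1(\fl_0,\mathfrak w)=0$,
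the map $d$ is injective on that complement. Hence $\varphi_0=0$.

It follows that $\fs$ contains a conjugate of $\fl_0$. This conjugate is the
special linear algebra of a $b$-dimensional space $E_1$, acting by zero on a
complement $E_2$. It contains the Lie algebra of $L_E$ for every
$E\subset E_1\cap E_2^\perp$, and
\begin{equation}\label{eq:orth}
 \dim(E_1\cap E_2^\perp)\ge2b-n'.
\end{equation}
This dimension is at least $k$.
\end{proof}

We use two standard facts repeatedly. Let $L'=L_E$ with $\dim E\ge2$, or
$L'=G$. First, in an ergodic probability-preserving action of $L'$, every
closed noncompact subgroup is ergodic, by the Howe--Moore theorem
\cite[Section~2.2]{Zimmer}. Second, a finite $L'$-invariant measure on the
projective space of a finite-dimensional module is carried by lines of fixed
vectors. The reason is that a nonfixed line is not recurrent under a
unipotent one-parameter group. We call the second fact \emph{unipotent
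recurrence}. It applies to Grassmannians through the Pl\"ucker embedding.

\subsection{Invariant measures on the suspension}

Let $\Gamma\to K$ be the Bohr compactification. The image of $\Gamma$ is
dense, and every homomorphism from $\Gamma$ to a compact Lie group extends
to $K$. By property $(T)$, the group $\Gamma$ has only countably many
finite-dimensional irreducible unitary representations, so $K$ is
metrizable. Embed $\Gamma$ diagonally in $\hG=G\times K$, and put
\[
 Z=\hG/\Gamma,\qquad \hX=(\hG\times M)/\Gamma=Z\times_{G/\Gamma}X.
\]
The action of $G$ on $Z$ is ergodic. A probability on a bundle over $Z$ is
Haar-projecting if its image is the invariant probability on $Z$.

\begin{lemma}[Existence of Levi-invariant measures]\label{lem:measure}
Let $\Gamma$ act smoothly on a closed manifold of dimension at most $m$, and
let $D$ be a nonempty closed invariant subset. Then $(G\times D)/\Gamma$ and
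$(\hG\times D)/\Gamma$ carry ergodic Haar-projecting $L$-invariant
probabilities.
\end{lemma}
\begin{proof}
Replacing $\Gamma$ by the stabilizer of a component meeting $D$, we may
assume that the manifold is connected when constructing a measure on
$(G\times D)/\Gamma$. The upper triangular group $P<G$ is amenable and $D$
is compact. Hence there is an ergodic Haar-projecting $P$-invariant
probability on this space. By \cite[Proposition~5.1 and Claim~5.2]{BRHW}, it
is invariant under each root group whose root is not positively proportional
to one of its fiberwise Lyapunov exponents. There are at most $m$ exponents,
and distinct roots of $G$ are not positively proportional. The stabilizer of
the measure thus has codimension at most $m$. By Lemma~\ref{lem:subalg}, a
translate of the measure by $\SO(n)$ is $L$-invariant. Its $K$-invariant
lift is an $L$-invariant probability on $(\hG\times D)/\Gamma$. Since $L$ is
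ergodic on the bases, almost every ergodic component of either measure is
Haar-projecting.
\end{proof}

\subsection{Linearizing coordinates}

The following theorem is due to Rodriguez Hertz and Wang.

\begin{theorem}[Analytic germ cocycle superrigidity]\label{thm:germ}
Let $L'=L_E$ with $\dim E\ge3$, and let $\mu$ be an ergodic Haar-projecting
$L'$-invariant probability on $X$ or $\hX$. There are a representation $\pi$
of $L'$ on a Euclidean space $V$ of dimension $m$, a compact group
$C<\operatorname O(V)$ commuting with $\pi(L')$, a measurable $C$-valued
cocycle $\kappa$, and a measurable family of analytic coordinate germs
$\Phi_x$ from $(V,0)$ to the fiber through $x$, with $\Phi_x(0)=x$, such that
\begin{equation}\label{eq:germ}
 l\circ\Phi_x=\Phi_{lx}\circ\pi(l)\kappa(l,x)
\end{equation}
for every $l\in L'$ and almost every $x$. The germs and their inverses have
positive measurable radii.
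\end{theorem}

This is \cite[Theorem~5.5]{RHW}, which converts a formal solution of
\eqref{eq:germ} into an analytic one. The formal solution is provided by
\cite[Proposition~2.2]{RHW}. That proposition is stated for lattices. Its
proof applies to $L'$ on using \cite[Theorem~1.4]{FM} in place of
\cite[Theorem~1.5]{FM}, as is done in Part~II of \cite{RHW}. The jet cocycles
are integrable for every lattice $\Gamma$ by \cite[Lemmas~9.5 and~9.6]{RHW}.

Let $\Omega_x\subset V$ be the set of $v$ such that $\Phi_x$ continues
analytically along the segment $[0,v]$ as a local diffeomorphism into its
fiber. This set is open and star-shaped, and it depends measurably on $x$.
We keep the name $\Phi_x$ for the continuation. Each $l$ is a global analytic
diffeomorphism between fibers. Consequently
$\Omega_{lx}=\pi(l)\kappa(l,x)\Omega_x$, and \eqref{eq:germ} holds on all of
$\Omega_x$.

\section{Homogeneity of Levi-invariant measures}\label{sec:homog}

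Fix an ergodic Haar-projecting $L$-invariant probability $\mu$ on $X$, and
apply Theorem~\ref{thm:germ} with $L'=L$.

\subsection{The space of charts}

After a measurable $C$-valued change of the germs, and after replacing $C$
by a closed subgroup, we may assume that the skew product $X\times_\kappa C$
is ergodic for $\eta=\mu\times\mathrm{Haar}$ \cite{ZimmerExt}. Identify its
point $(x,c)$ with the germ $\Phi_x\circ c$. We obtain a set $Y$ of germs.
We write $\Phi_y$ for $y\in Y$ regarded as a map, $\Omega_y$ for its domain,
and $x(y)=\Phi_y(0)$. The action is
\begin{equation}\label{eq:Y}
 \Phi_{ly}=l\circ\Phi_y\circ\pi(l)^{-1}.
\end{equation}
By \cite[Proposition~B.5]{Zimmer}, we may assume that $Y$ is invariant under
\eqref{eq:Y} and consists of exactly one $C$-orbit over each point of an
invariant conull subset of $X$. A point of $Y$ is determined by its $1$-jet.
We give $Y$ the topology of the fiberwise frame bundle, on which $L$ acts
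continuously.

Lusin's theorem gives a compact set $Y_0\subset Y$ with $\eta(Y_0)>0.999$
and a ball $B\subset V\otimes\C$ about zero with the following property. For
$y\in Y_0$, the map $\Phi_y$ extends to a holomorphic embedding of $2B$ into
a complexification of its fiber, depending continuously on $y$. Two points
of $Y_0$ with the same center differ by an element of $C$. By compactness
there is $\delta_0>0$, smaller than the radius of $B$, such that:
\begin{quote}
$(*)$ If $y,y'\in Y_0$ and $x(y')=\Phi_y(v)$ with $|v|\le\delta_0$, then
$\Phi_y^{-1}\Phi_{y'}$ is a holomorphic map $B\to2B$. Its uniform distance
from $C$ tends to zero with $|v|$.
\end{quote}

Let $v\in V$ and $|v|\le\delta_0$. The condition $v\in\Omega_y$ holds on
$Y_0$ and is invariant under the stabilizer of $v$ in $L$. This stabilizer is
noncompact by Lemma~\ref{lem:rep}, so the condition holds almost everywhere.
Define
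\[
 T_v:Y\to X,\quad T_v(y)=\Phi_y(v),\qquad
 \Sigma=\{v:|v|\le\delta_0,\ (T_v)_*\eta=\mu\}.
\]
The set $\Sigma$ is closed, because $v_j\to v$ implies $T_{v_j}\to T_v$
almost everywhere.

\subsection{The group of symmetries}

Let $\tau$ be a germ at $0$ of an analytic local diffeomorphism of $V$, with
$\tau(0)\in\Omega_y$. We write $y\tau$ for the germ $\Phi_y\circ\tau$.

\begin{lemma}[Constant changes of coordinates]\label{lem:tau}
For $v\in\Sigma$ there is a germ $\tau$ with $\tau(0)=v$ such that
$y\tau\in Y$ for almost every $y$. It is unique up to right composition with
$C$. It commutes with $\pi(u_t)$ for each unipotent one-parameter group
$u_t$ of $L$ fixing $v$. The map $y\mapsto y\tau$ preserves $\eta$.
\end{lemma}
\begin{proof}
For almost every $y$, the point $T_v(y)$ is the center of one $C$-orbit in
$Y$. This orbit has the form $y\tau_yC$, with $\tau_y(0)=v$. If $u_t$ fixes
$v$, then \eqref{eq:Y} gives
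\[
 \tau_{u_ty}C=\pi(u_t)\,\tau_y\,\pi(u_t)^{-1}C .
\]
Each Taylor coefficient of $\pi(u_t)\tau_y\pi(u_t)^{-1}$ is a polynomial in
$t$. Its norm depends only on the coset $\tau_{u_ty}C$. By Poincar\'e
recurrence it is bounded along an unbounded sequence of times, so the
polynomial is constant. Thus $\tau_y$ commutes with $\pi(u_t)$, and the coset
$\tau_yC$ is a $u_t$-invariant function of $y$. There is at least one
nontrivial such group $u_t$, so this coset is a constant $\tau C$.

The image of $\eta$ under $y\mapsto y\tau$ is $u_t$-invariant and projects to
$\mu$. The average of its $C$-translates is therefore $\eta$. Since $\eta$ is
$u_t$-ergodic, this image equals $\eta$.
\end{proof}

We call the germs in Lemma~\ref{lem:tau} \emph{symmetries}. If $\tau$ is a
symmetry, both $y$ and $y\tau$ lie in $Y_0$ on a set of positive measure. By
$(*)$, the germ $\tau$ is holomorphic on $B$, and it is close to $C$ when
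$\tau(0)$ is small. The symmetries fixing zero are the elements of $C$.

\begin{lemma}[The symmetry group]\label{lem:H}
There is a simply connected Lie group $H$ with an analytic local action
$h\mapsto\tau_h$ near $0\in V$, such that the germs $\tau_h$ with $h$ near
$e$ are exactly the symmetries near the identity. The maps
$y\mapsto y\tau_h$ extend to a measure-preserving right action of $H$ modulo
null sets. The group $L$ acts on $H$ by automorphisms, and
$l(yh)=(ly)\,l(h)$. Near zero, $\Sigma$ is an analytic submanifold. If
$V_\Sigma$ is its tangent space at zero and $\fc$ is the Lie algebra of $C$,
there is an exact sequence of $L$-modules
\begin{equation}\label{eq:exact}
 0\longrightarrow\fc\longrightarrow\fh\longrightarrow V_\Sigma
 \longrightarrow0,
\end{equation}
in which $L$ acts trivially on $\fc$.
\end{lemma}
\begin{proof}
Let $\tau,\tau'$ be symmetries with $\tau(0),\tau'(0)$ small. If $y$ and
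$y\tau$ lie in $Y_0$, then $\Phi_{y\tau}=\Phi_y\circ\tau$ on $B$. Hence
\[
 (y\tau)\tau'=y(\tau\tau'),\qquad (y\tau)\tau^{-1}=y
\]
on a set of positive measure. By Lemma~\ref{lem:rep}, a nontrivial unipotent
group $u_t$ fixes both $\tau(0)$ and $\tau'(0)$. It commutes with $\tau$ and
$\tau'$, so the set where the displayed identities hold is $u_t$-invariant.
They therefore hold almost everywhere. It follows that $\tau\tau'$ and
$\tau^{-1}$ are symmetries.

The symmetries with $|\tau(0)|\le\delta_0$ form a compact set for locally
uniform convergence on $B$. To see this, let $\tau_j\to\tau$, using Montel's
theorem. Then $\tau(0)\in\Sigma$. For a positive-measure set of $y\in Y_0$ we
have $y\tau_j\in Y_0$ for infinitely many $j$, and hence $y\tau\in Y_0$. So
$\tau$ belongs to the coset of symmetries over $\tau(0)$.

The symmetries near the identity thus form a locally compact local group. It
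embeds in the group of automorphisms of $(Y,\eta)$, and it is a neighborhood
of the identity in the group it generates. This locally compact group has no
small subgroups. Indeed, for $\tau$ close to the identity and
$w\in\frac14B$, Cauchy's estimate gives
$|\tau^2(w)-w|\ge\frac32|\tau(w)-w|$. It is therefore a Lie group \cite{MZ}.
Let $H$ be the universal cover of its identity component. A continuous local
action of a Lie group by analytic maps is jointly analytic \cite{BM}.

Every small $v\in\Sigma$ is $\tau_h(0)$ for some $h$ near $e$, and the local
stabilizer of zero is $C$. Hence $\Sigma$ is locally the orbit of zero.
Finally, \eqref{eq:Y} gives $l(y\tau)=(ly)(\pi(l)\tau\pi(l)^{-1})$.
Conjugation by $\pi(l)$ thus preserves the symmetries near the identity. This
defines the action of $L$ on $H$ and gives \eqref{eq:exact}.
\end{proof}

\subsection{Unipotent drift}

Choose an $L$-invariant complement $V'$ to $V_\Sigma$ in $V$, and let $u_t$
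be a root subgroup of $L$. By Lemma~\ref{lem:rep} we have $\pi(u_t)=I+tA$
with $A^2=0$.

Choose a compact set $Y_1\subset Y_0$ with $\eta(Y_1)>0.999$, such that the
forward $u_t$-orbit of each point of $Y_1$ equidistributes for $\eta$ and
visits $Y_0$ with frequency $\eta(Y_0)$. Let $Y_2$ be the set of $y\in Y_1$
such that
\[
 \operatorname{Leb}\{t\in[0,T]:u_ty\in Y_1\}\ge0.9\,T
 \qquad\text{for every }T>0.
\]
The maximal ergodic inequality gives $\eta(Y_2)>0.98$.

\begin{lemma}[No transverse returns]\label{lem:drift}
There is $\varepsilon>0$ with the following property. If $y,y'\in Y_2$ and
$x(y')=\Phi_y(v)$ with $v\in V'$ and $|v|<\varepsilon$, then $v=0$.
\end{lemma}
\begin{proof}
\emph{Step 1: a fixed displacement belongs to $\Sigma$.}
Suppose that $y,y'\in Y_1$ and $x(y')=\Phi_y(w)$, where $|w|\le\delta_0$ and
$Aw=0$. Then $u_tx(y')=T_w(u_ty)$ for all $t$. A weak limit of the empirical
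measures along $(u_ty,u_tx(y'))$ is a $u_t$-invariant joining of $\eta$ and
$\mu$. It gives positive mass to the compact graph of $T_w|_{Y_0}$. The graph
of $T_w$ is invariant. The restriction of the joining to that graph thus has
nonzero invariant marginals bounded by $\eta$ and $\mu$. By ergodicity these
marginals are multiples of $\eta$ and $\mu$. Hence $w\in\Sigma$.

\emph{Step 2: drift.}
Choose $\delta\le\delta_0$ so that zero is the only vector of
$\Sigma\cap V'$ of norm at most $\delta$. Suppose that
$x(y_j')=\Phi_{y_j}(v_j)$, where $y_j,y_j'\in Y_2$, $0\ne v_j\in V'$ and
$v_j\to0$. By Step~1, $Av_j\ne0$ for large $j$. Put $s_j=\delta/|Av_j|$. The
definition of $Y_2$ gives $t_j\in[s_j/2,s_j]$ such that $u_{t_j}y_j$ and
$u_{t_j}y_j'$ both lie in $Y_1$. By \eqref{eq:Y},
\[
 x(u_{t_j}y_j')=\Phi_{u_{t_j}y_j}(v_j+t_jAv_j).
\]
Along a subsequence we obtain $y,y'\in Y_1$ and $w\in V'$ with
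$x(y')=\Phi_y(w)$, $Aw=0$ and $\delta/2\le|w|\le\delta$. This contradicts
Step~1.
\end{proof}

By Mackey's theorem \cite{Mackey}, the actions of $L$ and $H$ can be realized
pointwise on a model of $(Y,\eta)$. We keep the notation $Y$ for this model.
The orbits of $H$ lie in the fibers over $G/\Gamma$. The stabilizers
$\Lambda_y<H$ satisfy
\begin{equation}\label{eq:stab}
 \Lambda_{ly}=l(\Lambda_y),\qquad\Lambda_{yh}=h^{-1}\Lambda_yh.
\end{equation}

\begin{proposition}[Homogeneous fibers]\label{prop:homog}
Almost every $\Lambda_y$ is a lattice in $H$. There is an integer $q$ such
that almost every conditional measure $\eta_z$, $z\in G/\Gamma$, gives mass
$1/q$ to each of $q$ orbits of $H$.
\end{proposition}
\begin{proof}
Choose a small ball $\Sigma_0$ about zero in $\Sigma$, with a smooth measure,
and an analytic family of symmetries $\tau_s$, $s\in\Sigma_0$, with
$\tau_s(0)=s$ and $\tau_0=\mathrm{id}$. The map $(s,v)\mapsto\tau_s(v)$ is a
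diffeomorphism from a neighborhood of $\overline\Sigma_0\times\{0\}$ in
$\Sigma\times V'$ to an open subset of $V$. Let $Y_3$ be the set of
$y\in Y_0$ for which $y\tau_s\in Y_2$ on more than nine tenths of $\Sigma_0$.
Fubini's theorem gives $\eta(Y_3)>0$.

Let $y,y'\in Y_3$ lie in the same fiber and be sufficiently close. Then
$\theta=\Phi_y^{-1}\Phi_{y'}$ is close to the identity on $B$. For
$s'\in\Sigma_0$ write $\theta(s')=\tau_s(v)$ with $v\in V'$. The map
$s'\mapsto s$ is $C^1$-close to the identity, and $|v|<\varepsilon$. We can
therefore choose $s'$ so that $y\tau_s$ and $y'\tau_{s'}$ both lie in $Y_2$.
Since $x(y'\tau_{s'})=\Phi_{y\tau_s}(v)$, Lemma~\ref{lem:drift} gives $v=0$.
These two charts then differ by an element of $C$. Thus
$\theta\in\tau_sC\tau_{s'}^{-1}$ is a symmetry, and $y'=y\tau_{h_0}$ for some
$h_0$ near $e$.

By Fubini's theorem, for almost every $y$ the point $yh$ of the model equals
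$y\tau_h$ for almost every small $h$. If $y$ and $y'$ above both have this
property, then $y'h=y(h_0h)$ for almost every small $h$. Up to a null set,
each fiber of $Y_3$ is therefore contained in finitely many orbits. The
function $y\mapsto\eta_z(yH)$, where $z$ is the base point of $y$, is thus
positive on a set of positive measure. It is $L$-invariant, so it is almost
everywhere a constant $1/q$.

Distinct small $h$ give distinct germs $y\tau_h$. Hence $h\mapsto yh$ is
injective on a conull subset of a neighborhood of $e$, and $\Lambda_y$ is
discrete. Almost every $\eta_z$ is $H$-invariant. Its restriction to $yH$ is
a finite nonzero invariant measure on $\Lambda_y\backslash H$.
\end{proof}

\section{The toral alternative}\label{sec:toral}

We keep the notation of Section~\ref{sec:homog}.

\begin{proposition}[Arithmeticity]\label{prop:toral}
If $L$ acts nontrivially on $\fh$, then $\mu$ is toral, and a finite-index
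subgroup of $\Gamma$ embeds in $\GL(m,\Z)$.
\end{proposition}
\begin{proof}
Let $R$ and $N$ be the radical and the nilradical of $H$. Both are simply
connected. Write $\fl\cdot\fh$ for the sum of the nontrivial $L$-submodules
of $\fh$.

\emph{Step 1: the orbits of $N$ are compact.}
Derivations of the Lie algebra of $H/R$ are inner. If $L$ acted nontrivially
on that algebra, it would contain the adjoint module of $L$. This is excluded
by \eqref{eq:exact} and Lemma~\ref{lem:rep}. Since derivations map the
radical into the nilradical, we get
\begin{equation}\label{eq:nil}
 \fl\cdot\fh\subset\fn .
\end{equation}

Let $R_y$ be the identity component of the closure of $R\Lambda_y$. It is
solvable by Auslander's theorem, and $\Lambda_y\cap R_y$ is a lattice in it
\cite[Theorem~8.24 and Lemma~1.6]{Raghunathan}. By Mostow's theorem,
$\Lambda_y$ meets the nilradical $N_y$ of $R_y$ in a cocompact lattice
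\cite[Theorem~3.3]{Raghunathan}. The Lie algebra $\fn_y$ contains $\fn$, so it
is $L$-invariant by \eqref{eq:nil}. Equation~\eqref{eq:stab} then gives
$\fn_{ly}=\fn_y$. By ergodicity $\fn_y$ is almost everywhere constant, and by
\eqref{eq:stab} again it is an ideal of $\fh$. Being nilpotent, it equals
$\fn$. Thus $\Lambda_y\cap N$ is a cocompact lattice in $N$. By
\eqref{eq:nil}, $L$ acts nontrivially on $N$. Hence $\mu$ is toral.

\emph{Step 2: an equivariant lattice in a vector space.}
An element of $\fc\cap\fn$ acts on $\fh$ both semisimply and nilpotently, so
it is central. Therefore $\fc_0=\fc\cap\fn$ is the Lie algebra of the closed
subgroup of $C$ centralizing $\fh$. The group $\exp\fc_0<N$ acts on $Y$
through a compact torus, so it meets $\Lambda_y$ in a lattice. Consequently
$\Lambda_y\cap N$ projects to a lattice $\Lambda_y'$ in the vector group
\[
 W=\fn/([\fn,\fn]+\fc_0).
\]
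By \eqref{eq:exact}, $d=\dim W$ is at most $m$. The representation $\pi_W$ of
$L$ on $W$ is nontrivial, because otherwise $L$ would act trivially on
$\fn/[\fn,\fn]$ and hence on $\fn$. The group $H$ acts on $W$ through $H/N$,
on which $L$ acts trivially. So the image of $H$ lies in the centralizer
$\mathcal Z$ of $\pi_W(L)$ in $\GL(W)$.

The covolume of $\Lambda_y'$ is $L$-invariant, hence constant. Normalize it
to one, and let $\nu$ be the image of $\eta$ on
\[
 G/\Gamma\times\SL(d,\R)/\SL(d,\Z)
\]
under $y\mapsto(z,\Lambda_y')$. It is invariant and ergodic under
$\Delta L=\{(l,\pi_W(l)):l\in L\}$. By Proposition~\ref{prop:homog} and
\eqref{eq:stab}, each conditional measure of $\nu$ over $G/\Gamma$ is carried
by finitely many $\mathcal Z$-orbits.

\emph{Step 3: a representation of $G$.}
By Ratner's theorem \cite{Ratner}, $\nu$ is the invariant probability on a
closed orbit of a connected closed subgroup $J\supset\Delta L$ of
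$G\times\SL(d,\R)$. Conjugating $\Gamma$ and changing the basis of $W$, we
may assume that the orbit contains the base point. Then
$\Delta=J\cap(\Gamma\times\SL(d,\Z))$ is a lattice in $J$. Since $\nu$ is
Haar-projecting, $J$ projects onto $G$, and $\Delta$ projects onto a
finite-index subgroup of $\Gamma$.

Let $J_0<\SL(d,\R)$ be the identity component of the kernel of $J\to G$. It
preserves the conditional measures of $\nu$. By Step~2 it is covered, up to a
null set, by countably many cosets of $\mathcal Z$. Thus $J_0\cap\mathcal Z$
has positive measure in $J_0$, and $J_0\subset\mathcal Z$.

The centralizer of $J_0$ in the Lie algebra of $J$ is an ideal containing the
Lie algebra of $\Delta L$. It maps onto the simple algebra $\fg$ with central
kernel. Its derived algebra is therefore the graph of a representation of
$\fg$. This integrates to a representation $\rho$ of $G$ extending $\pi_W$.
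The group $J_0$ commutes with $\rho(G)$, and
\[
 J=\{(g,\rho(g)j):g\in G,\ j\in J_0\}.
\]

\emph{Step 4: integrality.}
Let $\Delta_2<\SL(d,\Z)$ be the projection of $\Delta$, and let $\mathbf J$
be the identity component of its Zariski closure. This is a $\Q$-group. It
contains $\rho(G)$ by the Borel density theorem, since $\rho(G)$ is generated
by unipotent one-parameter groups. It normalizes the Zariski closure of
$\rho(G)$, because $\Delta_2$ does. The product $\mathbf G_1$ of the Galois
conjugates of that closure is thus a $\Q$-simple semisimple normal subgroup
of $\mathbf J$.

Conjugation gives a surjective $\Q$-morphism
$\mathbf J\to\mathbf G_1^{\mathrm{ad}}$. It maps $\Delta_2\cap\mathbf J$ into
an arithmetic subgroup \cite[Theorem~8.9]{Borel}. By $\Q$-simplicity, an
element of $\mathbf G_1^{\mathrm{ad}}(\Q)$ is determined by its action on the
factor $\rho(G)$. The element $\rho(\gamma)j$ of $\Delta_2$ acts on that
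factor as conjugation by $\rho(\gamma)$. We obtain a homomorphism with finite
kernel from a finite-index subgroup of $\Gamma$ to an arithmetic subgroup of
$\mathbf G_1^{\mathrm{ad}}$. A torsion-free finite-index subgroup of
$\mathbf G_1(\Z)$ maps isomorphically onto another arithmetic subgroup of
$\mathbf G_1^{\mathrm{ad}}$. Hence a torsion-free finite-index subgroup of
$\Gamma$ embeds in $\mathbf G_1(\Z)<\GL(d,\Z)$.
\end{proof}

\section{The isometric alternative}\label{sec:isometric}

\subsection{Compact cocycles}

\begin{proposition}[Trivialization over $Z$]\label{prop:compact}
Every measurable cocycle $\kappa$ of $L$ over $G/\Gamma$ with values in a
compact Lie group $C$ becomes a coboundary when pulled back to $Z$.
\end{proposition}
\begin{proof}
As before, we may assume that the skew product $P=G/\Gamma\times_\kappa C$ is
ergodic. A \emph{lift} of $g\in G$ is a transformation
$(z,c)\mapsto(gz,\varphi(z)c)$ of $P$, with $\varphi$ measurable, taken modulo
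null sets. Suppose that a lift of the identity commutes with a closed
noncompact subgroup of $L$. Then $c^{-1}\varphi(z)c$ is invariant under that
subgroup, hence constant. So the lift is multiplication by a central element
of $C$, and it commutes with all lifts.

For a three-element set $I\subset\{1,\dots,k\}$, let $L_I\cong\SL(3,\R)$ be
the block on the coordinates in $I$. Let $G_I\cong\SL(n-3,\R)$ be the block
on the remaining coordinates.

\emph{Step 1: each $g\in G_I$ has a lift commuting with $L_I$.}
It suffices to treat $g$ near the identity. Embed $C$ in a unitary group.
The formula
\[
 (U_l\xi)(lz)=\kappa(l,gz)\,\xi(z)\,\kappa(l,z)^{-1}
\]
defines a unitary representation of $L_I$ on square-integrable matrix-valued
functions $\xi$. As $g\to e$, the constant identity matrix becomes almost
invariant, uniformly on compact subsets of $L_I$. Property $(T)$ gives an
invariant $\xi$ close to it in $L^2$. The distance from $\xi(z)$ to $C$ is
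invariant, so it is constant and small. The nearest point $\varphi(z)\in C$
is then unique, and it satisfies
$\varphi(lz)\kappa(l,z)=\kappa(l,gz)\varphi(z)$. This is the required lift.

\emph{Step 2: the lifts form an action of $G_I$.}
The lifts in Step~1 form a central extension of $G_I$. The Steinberg group is
the universal central extension of $G_I$, so it maps to the group of these
lifts. Its kernel over $G_I$ is generated by Steinberg symbols, which can be
written using any fixed pair of indices \cite[Sections~6--7]{Steinberg}. Two
lifts of a homomorphism from a perfect group to a central extension coincide.
On the Steinberg group of the block $L\cap G_I\cong\SL(k-3,\R)$, our map is
therefore the given action of $L$. In particular it kills the symbols. We
obtain a homomorphism $\sigma_I$ from $G_I$ to the lifts commuting with
$L_I$, and it agrees with the given action on $L\cap G_I$.

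\emph{Step 3: the lifts form an action of $G$.}
If $|I\cap I'|=2$, then $\sigma_I$ and $\sigma_{I'}$ both commute with the
noncompact group $L_I\cap L_{I'}$. On the perfect group $G_I\cap G_{I'}$ they
differ by a homomorphism to the center of $C$, so they agree. Changing one
index at a time, we see that the lift $\sigma_I(e_{ij}(t))$ of an elementary
matrix is the same for all $I$ avoiding $i$ and $j$. Each relation in
Steinberg's presentation of $G$ involves at most four indices. Since $k\ge8$,
it lies in some $G_I$. The lifts therefore define a homomorphism on $G$
extending the action of $L$.

Every root subgroup of $G$ is conjugate to one in $L$, so this homomorphism
is continuous on root subgroups. Gaussian elimination shows that it is
measurable on $G$, hence continuous. Thus $\kappa$ extends to a measurable
cocycle of $G$. A cocycle over the transitive space $G/\Gamma$ is induced, up
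to cohomology, by a homomorphism $\Gamma\to C$
\cite[Proposition~4.2.13]{Zimmer}. That homomorphism extends to $K$, so its
cocycle is a coboundary over $Z$.
\end{proof}

\subsection{Invariant measures are graphs}

Let $\mathcal S$ be the space of measurable sections of $\hX\to Z$ modulo
null sets, with the topology of convergence in measure. It is a Polish space,
and $\hG$ acts continuously on it by $(hf)(z)=hf(h^{-1}z)$. Write
$\mathcal S^{L'}$ for the fixed set of a subgroup $L'$. In the rest of this
section, and in the next, we assume:
\begin{quote}
(I) For every ergodic Haar-projecting $L$-invariant probability on $X$, the
group $L$ acts trivially on the Lie algebra $\fh$ of Lemma~\ref{lem:H}.
\end{quote}

\begin{proposition}[Compactness of the invariant sections]\label{prop:graphs}
Under \textup{(I)}, the set $\mathcal S^L$ is nonempty and compact. For each
$f\in\mathcal S^L$ there are a representation $\pi$ of $L$ on $V=\R^m$ and
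measurable analytic coordinate germs $\Phi_z$ centered at $f(z)$, such that
\begin{equation}\label{eq:exactgerm}
 l\circ\Phi_z=\Phi_{lz}\circ\pi(l)
\end{equation}
for every $l\in L$ and almost every $z\in Z$.
\end{proposition}
\begin{proof}
Let $\widehat\mu$ be an ergodic Haar-projecting $L$-invariant probability on
$\hX$. Apply Section~\ref{sec:homog} to its image $\mu$ on $X$. By (I) and
\eqref{eq:stab}, the stabilizer $\Lambda_y$ is an $L$-invariant function of
$y$. It is thus almost everywhere a constant $\Lambda$, which is normal in
$H$. The group $H/\Lambda$ has finite Haar measure, so it is compact. It acts
freely on $Y$ and commutes with $L$. By Proposition~\ref{prop:homog},
\[
 Y\cong G/\Gamma\times Q,\qquad Q=(H/\Lambda)\times\{1,\dots,q\},
\]
where $L$ acts through a cocycle in the compact Lie group
$(H/\Lambda)\wr S_q$. Proposition~\ref{prop:compact} identifies
$Z\times_{G/\Gamma}Y$ with $Z\times Q$, with $L$ acting trivially on $Q$.

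Lift $\widehat\mu$ to $Z\times_{G/\Gamma}Y$ using Haar measure on the
$C$-fibers, and take a typical ergodic component. It projects to
$\widehat\mu$, and it is the product of Haar measure on $Z$ with a point mass
on $Q$. It is therefore the graph of an $L$-equivariant map $z\mapsto y(z)$.
Hence $\widehat\mu$ is the graph of a section in $\mathcal S^L$, and the
germs $\Phi_{y(z)}$ satisfy \eqref{eq:exactgerm}.

Lemma~\ref{lem:measure} now shows that $\mathcal S^L$ is nonempty. The graph
measure of any $f\in\mathcal S^L$ is ergodic, so \eqref{eq:exactgerm} holds
for $f$. For a sequence $f_j\in\mathcal S^L$, the graph measures are tight,
since $M$ is compact. A weak limit is $L$-invariant and Haar-projecting. It
is ergodic, because limits of ergodic measures for a group with property
$(T)$ are ergodic \cite{GW}. So it is the graph of some $f\in\mathcal S^L$.
By Lusin's theorem, weak convergence of graph measures to a graph measure
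implies convergence of the sections in measure.
\end{proof}

\section{The manifold of sections}\label{sec:manifold}

\subsection{Local rigidity of invariant sections}

\begin{lemma}[Nearby invariant sections]\label{lem:local}
Let $L'=L_E$ with $\dim E\ge3$, and let $f\in\mathcal S^{L'}$. Let $\Phi_z$,
$\pi$ and $\kappa$ satisfy the conclusion of Theorem~\ref{thm:germ} for the
graph of $f$. For every small $\varepsilon>0$, each $f'\in\mathcal S^{L'}$
sufficiently close to $f$ has the form
\[
 f'(z)=\Phi_z(v(z)),\qquad v(z)\in V^{L'},\qquad |v(z)|<\varepsilon,
 \qquad v(lz)=\kappa(l,z)v(z).
\]
In particular, a neighborhood of $f$ in $\mathcal S^{L'}$ embeds in $\R^m$.
\end{lemma}
\begin{proof}
Let $f_j\to f$ in $\mathcal S^{L'}$. Choose a measurable radius on which
$\Phi_z$ is injective. Put $v_j(z)=\Phi_z^{-1}(f_j(z))$ when $f_j(z)$ lies in
the image of that ball, and $v_j(z)=0$ otherwise. Then $v_j\to0$ in measure.
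For each fixed $l\in L'$, the identity
\[
 v_j(lz)=\pi(l)\kappa(l,z)v_j(z)
\]
holds on a set of measure tending to one.

Let $V_1$ be the invariant complement of $V^{L'}$, and let $w_j$ be the
$V_1$-component of $v_j$. Restrict Haar measure to $\{w_j\ne0\}$, push it to
$\mathbb P(V_1)$ by $z\mapsto[w_j(z)]$, and average the result over $C$. Every
weak limit of these measures is $L'$-invariant. It is zero by unipotent
recurrence. Thus $v_j(z)\in V^{L'}$ on a set of measure tending to one.

Let $B_\varepsilon$ be the $\varepsilon$-ball of $V^{L'}$. The condition that
$\Phi_z$ be defined and injective on $B_{2\varepsilon}$ is $L'$-invariant.
For small $\varepsilon$ it holds with positive probability, hence almost
everywhere. The condition $f_j(z)\in\Phi_z(B_\varepsilon)$ is also invariant,
and it holds with positive probability for large $j$. So it too holds almost
everywhere. Injectivity gives a unique $v(z)$ and its equivariance.

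The inner product of two measurable solutions of $v(lz)=\kappa(l,z)v(z)$ is
constant. These solutions therefore form a space of dimension at most $m$. On
the closed $\varepsilon$-ball of this space, the map
$v\mapsto(z\mapsto\Phi_z(v(z)))$ is continuous and injective. This proves the
last assertion.
\end{proof}

Define
\[
 \tM=\bigcup_{\dim E=3}\mathcal S^{L_E}\ \subset\ \mathcal S .
\]

\begin{lemma}[Growth of stabilizers]\label{lem:grow}
We have $\tM=\SO(n)\,\mathcal S^L$. This set is nonempty, compact and
$\hG$-invariant.
\end{lemma}
\begin{proof}
Let $f\in\mathcal S^{L_E}$ with $\dim E=3$. The group
$L_{E^\perp}\cong\SL(n-3,\R)$ commutes with $L_E$, so it acts continuously on
$\mathcal S^{L_E}$. By Lemma~\ref{lem:local} and invariance of domain, the
stabilizer of $f$ in this group has codimension at most $m$. By
Lemma~\ref{lem:subalg}, it contains $L_{E'}$ for some $E'$ of dimension $k$.
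Hence $f\in\SO(n)\,\mathcal S^L$. The reverse inclusion is clear.
Proposition~\ref{prop:graphs} shows that $\tM$ is nonempty and compact.

The group $K$ commutes with $G$, so it preserves $\tM$. If $g\in G$ and
$f\in\mathcal S^L$, then $gf$ is fixed by $gLg^{-1}$. As in \eqref{eq:orth},
this group contains some $L_E$ with $\dim E\ge2k-n\ge3$. Thus $gf\in\tM$.
\end{proof}

\subsection{Analytic coordinates}

Let $f\in\mathcal S^L$, and take the germs of Proposition~\ref{prop:graphs}.
If $v\in V$ is small, then $v\in\Omega_z$ on a set of positive measure. This
set is invariant under the noncompact stabilizer of $v$, so it is conull. We
can therefore define a section
\[
 f_v(z)=\Phi_z(v).
\]
By \eqref{eq:exactgerm}, $lf_v=f_{\pi(l)v}$. Lemma~\ref{lem:rep} shows that
$f_v\in\tM$.

From now on we regard a section as a measurable map $f:\hG\to M$ satisfying
$f(g\gamma)=\alpha(\gamma)^{-1}f(g)$. The action becomes
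$(hf)(g)=f(h^{-1}g)$.

\begin{proposition}[The analytic structure]\label{prop:atlas}
For $f\in\mathcal S^L$, the map $v\mapsto f_v$ is a homeomorphism from a
neighborhood of $0$ in $V$ onto a neighborhood of $f$ in $\tM$. The
$\hG$-translates of these charts make $\tM$ a closed analytic manifold of
dimension $m$. The group $\hG$ acts on it continuously by analytic
diffeomorphisms.
\end{proposition}
\begin{proof}
The map is continuous. It is injective on a small closed ball, since the
germs $\Phi_z$ are injective on such a ball for a positive-measure set of
$z$. We must show that the image of each ball about zero is a neighborhood of
$f$.

Let $f_j\to f$ in $\tM$. By Lemma~\ref{lem:grow}, $f_j$ is fixed by $L_{E_j}$
for some $E_j$ of dimension $k$. Since $\dim(E_j\cap\R^k)\ge2k-n\ge3$, there
is $o_j\in\SO(k)<L$ such that $o_jf_j$ is fixed by $L_{\R^3}$. The group
$\SO(k)$ is compact and fixes $f$, so $o_jf_j\to f$. Apply
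Lemma~\ref{lem:local} to $L_{\R^3}$, with the germs \eqref{eq:exactgerm} and
$\kappa$ trivial. The function $v(z)$ in that lemma is then constant. Thus
$o_jf_j=f_{v_j}$ with $v_j\to0$, and $f_j=f_{\pi(o_j)^{-1}v_j}$.

The translates of these charts cover $\tM$. Each translate $\psi:O\to\tM$
comes with a measurable family of analytic local diffeomorphisms
$\varphi_g:\Omega_g\to M$, $g\in\hG$, defined on open subsets of $V$, such
that for every $v\in O$,
\begin{equation}\label{eq:eval}
 v\in\Omega_g\quad\text{and}\quad\psi(v)(g)=\varphi_g(v)
 \qquad\text{for almost every }g.
\end{equation}
Let $\theta=(\psi')^{-1}\psi$ be a transition map, and let $v_0$ be a point of
its domain. Choose a countable dense subset of the domain containing $v_0$.
For almost every $g$, the identity $\varphi_g(v)=\varphi_g'(\theta(v))$ holds
on that subset. By continuity it holds on a neighborhood of $v_0$. Hence
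$\theta=(\varphi_g')^{-1}\varphi_g$ is analytic near $v_0$. The atlas is
$\hG$-invariant, so each element of $\hG$ acts analytically.
\end{proof}

By the theorems of Bochner and Montgomery \cite{BM,BM2}, the action of $G$ on
$\tM$ is jointly analytic, and $K$ acts through a compact Lie group.

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Evaluation at the identity}

A measurable section has no value at a prescribed point of $\hG$. We first
define evaluation on an open subset of $\tM$, and then use Levi-invariant
measures to remove the complement.

\begin{proposition}[Identification with $M$]\label{prop:eval}
Under \textup{(I)}, there is an analytic diffeomorphism $p:\tM\to M$ such
that $p(\gamma f)=\alpha(\gamma)p(f)$ for all $\gamma\in\Gamma$ and
$f\in\tM$.
\end{proposition}
\begin{proof}
\emph{Step 1: evaluation on an open set.}
Choose a jointly measurable function $e:\hG\times\tM\to M$ such that
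$e(\cdot,f)$ represents $f$ for every $f$. Give $\tM$ its smooth measure
class. For each $h$ we have $e(hg,hf)=e(g,f)$ almost everywhere. Hence there
is a measurable map $p:\tM\to M$ with $e(g,f)=p(g^{-1}f)$ for almost every
$(g,f)$. The equivariance of sections gives
$p(\gamma f)=\alpha(\gamma)p(f)$ almost everywhere.

Let $U\subset\tM$ be the union of the open sets on which $p$ agrees almost
everywhere with an analytic local diffeomorphism. Redefine $p$ on $U$ to be
that map. The set $U$ is $\Gamma$-invariant, and $p|_U$ is equivariant. Let
$\psi$ be a chart as in \eqref{eq:eval}. By Fubini's theorem, for almost
every $g$ we have $p(g^{-1}\psi(v))=\varphi_g(v)$ for almost every
$v\in O\cap\Omega_g$. Thus $g^{-1}\psi(O\cap\Omega_g)\subset U$, and the
equality holds on all of $O\cap\Omega_g$. Using \eqref{eq:eval} again, we
conclude that for \emph{every} $f\in\tM$,
\begin{equation}\label{eq:p}
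 g^{-1}f\in U\quad\text{and}\quad p(g^{-1}f)=f(g)
 \qquad\text{for almost every }g\in\hG .
\end{equation}

\emph{Step 2: Levi-invariant measures over $\tM$.}
The map $[g,f]\mapsto(g\Gamma,gf)$ identifies $(\hG\times\tM)/\Gamma$ with
$Z\times\tM$, where $L$ acts diagonally. Since $m<\dim L$, the stabilizer in
$L$ of any point of $\tM$ has a nonzero Lie algebra. For an $L$-invariant
probability on $\tM$, unipotent recurrence shows that this Lie algebra is
almost everywhere an ideal of $\fl$. The probability is therefore carried by
fixed points of $L$. It follows that every ergodic Haar-projecting
$L$-invariant probability on $Z\times\tM$ is $\mathrm{Haar}\times\delta_f$ for
some $f$. Considering both marginals gives the same statement for
$Z\times\tM\times\tM$.

\emph{Step 3: $U=\tM$.}
Suppose that the closed invariant set $D=\tM\setminus U$ is nonempty.
Lemma~\ref{lem:measure} gives an ergodic Haar-projecting $L$-invariant
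probability on its suspension. By Step~2, there is $f\in\tM$ with
$g^{-1}f\in D$ for almost every $g$. This contradicts \eqref{eq:p}. Thus $p$
is an analytic local diffeomorphism on the nonempty closed manifold $\tM$.
Since $M$ is connected, $p$ is a finite covering.

\emph{Step 4: $p$ is injective.}
The set
\[
 D'=\{(f,f')\in\tM\times\tM:p(f)=p(f'),\ f\ne f'\}
\]
is a closed manifold of dimension $m$ on which $\Gamma$ acts. If it is
nonempty, Lemma~\ref{lem:measure} and Step~2 give $f,f'\in\tM$ with
$(g^{-1}f,g^{-1}f')\in D'$ for almost every $g$. In particular $f\ne f'$. But
\eqref{eq:p} gives $f(g)=f'(g)$ almost everywhere, a contradiction.
\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that (I) holds. Transport the action of $\hG=G\times K$ from $\tM$ to
$M$ by the diffeomorphism of Proposition~\ref{prop:eval}. Its restriction to
the diagonal copy of $\Gamma$ is $\alpha$, so $\alpha$ extends. If (I) fails,
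Proposition~\ref{prop:toral} gives a toral measure and the embedding in
$\GL(m,\Z)$. It remains to show that the two alternatives exclude each other.

Let $\alpha=\beta\chi$ extend. Choose a $K_0$-invariant distance on $M$, and
define a distance on the fibers of $X$ by
\[
 d([g,x],[g,x'])=d(\beta(g)x,\beta(g)x').
\]
The map $[g,x]\mapsto K_0\beta(g)x$ is $G$-equivariant. It sends an
$L$-invariant probability $\mu$ on $X$ to one on $M/K_0$, whose
$K_0$-invariant lift to $M$ is $L$-invariant. As in Step~2 above, that lift
is carried by the fixed points of $\beta(L)$. Hence $L$ preserves the fiber
distance on a set of full $\mu$-measure.

Suppose that $\mu$ is toral, with $Y$ and $N$ as in
Definition~\ref{def:toral}, and let $x:Y\to X$ be the projection. Some
diagonal $a\in L$ contracts a nontrivial one-parameter subgroup of $N$. For
$h$ in that subgroup,
\[
 d\bigl(x(y),x(yh)\bigr)
 =d\bigl(x(a^jy),x((a^jy)\,a^j(h))\bigr).
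\]
The right side tends to zero in measure, since $a^j(h)\to e$. So
$x(yh)=x(y)$ almost everywhere. The same argument, applied to a bi-invariant
distance on the compact group fibers of $Y\to X$, gives $yh=y$ almost
everywhere. This contradicts local freeness.
\end{proof}

\subsection{The corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:arith}]
Let $\mathbf G$ be the simply connected $F$-form of $\SL_n$ defining
$\Gamma$. Suppose that a finite-index subgroup of $\Gamma$ embeds in
$\GL(m,\Z)$. By superrigidity \cite[Chapter~VIII]{Margulis}, the group
$\operatorname{Res}_{F/\Q}\mathbf G$ has a nontrivial $\Q$-representation of
dimension $m$. Each of its $[F:\Q]$ simple factors acts nontrivially, so
$m\ge n[F:\Q]$. Theorem~\ref{thm:main} gives (a).

In (b), let $\mathcal D$ be the division algebra. Since $m<n(n-1)/2$, the
nontrivial irreducible constituents of the representation over $\C$ are
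standard or dual. The corresponding isotypic components are defined over
$\Q$, and they are modules over $\mathcal D$ or its opposite algebra. A
nonzero such module has dimension at least $n^2>m$, a contradiction. Hence
$\alpha$ extends. Here $F=\Q$, so $\mathbf G$ has no compact Galois
conjugate. By superrigidity, $\chi$ has finite image.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
By Theorem~\ref{thm:main} we have $\alpha=\beta\chi$. If $\beta$ is
nontrivial, then $\SO(n)$ acts nontrivially on $M$. Otherwise the closure of
$\chi(\Gamma)$ is an infinite compact Lie group. Its identity component is
nonabelian, because finite-index subgroups of $\Gamma$ have finite
abelianization. In both cases a compact connected nonabelian Lie group acts
smoothly and effectively on $M$. Such a manifold is not aspherical \cite{CR},
and it admits a metric of positive scalar curvature \cite{LY}.
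\end{proof}

\end{document}
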